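\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\bB}{\mathbf B}

\title[Null-controllability of kinetic Fokker-Planck equations]{Null-controllability of kinetic Fokker-Planck equations on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider kinetic Fokker-Planck equations on a closed real-analytic Riemannian manifold, including Bismut's scalar hypoelliptic Laplacian, with a control localized in position. On negatively curved surfaces, and on hyperbolic manifolds of any dimension, they are null-controllable in every positive time from every non-empty open set. On an arbitrary manifold, the same holds from any Lipschitz open set whose closure meets all the geodesic segments of some fixed length. On round spheres, this condition is also necessary. This characterizes small-time null-controllability from Lipschitz open sets in constant curvature. The proofs rest on a local estimate for the analytic continuation of solutions along complexified trajectories.
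\end{abstract}

\maketitle

\section{Introduction}

\subsection{Null-controllability of hypoelliptic kinetic equations}
Let $M$ be a closed connected real-analytic Riemannian manifold of dimension $d$. The tangent bundle $TM$, with points $(x,v)$, carries the Liouville measure. We write $SM$ for the unit tangent bundle, $\varphi_s$ for the geodesic flow and $H$ for its generator. This work concerns the system
\begin{equation}\label{syst}
\left\lbrace\begin{array}{l}
\partial_tf+P(t)f=u(t,x,v)\mathbf 1_\omega(x),\quad (x,v)\in TM,\\
f|_{t=0}=f_0\in L^2(TM),
\end{array}\right.
\end{equation}
where $\omega\subset M$ is open and
\begin{equation}\label{P}
P(t)=H+F(t,x)\cdot\nabla_v-\dv_v\big(a(t,x)\nabla_v\big)+\kappa|v|^2,\qquad\kappa>0.
\end{equation}
Here $F$ is a real vector field, and $a$ is a real symmetric tensor which is uniformly positive definite. Both are measurable in $t\in\rr$ and uniformly analytic in $x$. This means that, in an analytic chart around each point, their coefficients extend holomorphically to a complex neighborhood, the neighborhood and the bounds being independent of $t$.

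When $a=\mathrm{Id}$, $\kappa=1/4$ and $F$ is a gradient, \eqref{P} is, up to an additive constant, the Kramers-Fokker-Planck operator conjugated by the square root of its Gibbs density. When $F=0$ and $a$ is a constant multiple of the identity, it is, up to normalization, Bismut's hypoelliptic Laplacian on functions \cite{Bi,BL}.

\begin{definition}[Null-controllability]
Equation \eqref{syst} is \emph{null-controllable from $\omega$ in time $T>0$} if every $f_0\in L^2(TM)$ is steered to $f(T)=0$ by some $u\in L^2((0,T)\times TM)$.
\end{definition}

\begin{definition}[Observability]
The adjoint equation $\partial_tg+P(T-t)^*g=0$ is \emph{observable from $\omega$ in time $T$} if, for some $C_T>0$, all its solutions satisfy
\begin{equation}\label{obs}
\|g(T)\|_{L^2(TM)}^2\le C_T^2\int_0^T\!\!\int_{\{x\in\omega\}}|g|^2\,dx\,dv\,dt .
\end{equation}
\end{definition}

These two properties are equivalent, and the best $C_T$ is the cost of the control (see the appendix).

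The heat equation on $M$ is null-controllable in any time from any non-empty open set \cite{LR,FI}. Beauchard and Pravda-Starov \cite{BPS} put forward the problem of finding how much of this survives for hypoelliptic equations. They prove null-controllability for non-autonomous Ornstein-Uhlenbeck equations on $\rr^n$ under a Kalman condition, extending \cite{LRM,Zh,BPS2}. Later works treat thick or moving control sets and further quadratic operators \cite{BJPS,Al,BEPS}, as well as approximate null-controllability \cite{AM}. These results rely on explicit formulas, or on the decay of Fourier or Hermite modes, which are available because the symbols are quadratic. They are also sensitive to the form of the operator: replacing $v\partial_x$ by $v^2\partial_x$ in the Kolmogorov equation destroys null-controllability from vertical strips \cite{Ko}; see also \cite{BHHR}. For sums of squares with variable analytic coefficients, minimal times were recently computed on almost-Riemannian surfaces \cite{BHT}.

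On curved manifolds, the regularity, the spectrum and the large time behavior of \eqref{P} have been studied in \cite{Bi,Le05,BL,Vi}. Geometric control conditions have been used in kinetic theory to obtain decay to equilibrium \cite{HKL,DHHM}. We know of no earlier null-controllability result for \eqref{syst} in the presence of curvature.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Let $\omega\subset M$ be a non-empty open set. Assume one of the following.
\begin{itemize}
\item[$(i)$] $M$ is a surface of negative curvature, or $M$ has constant negative curvature and any dimension $d\ge2$.
\item[$(ii)$] There is $L>0$ such that every geodesic segment of length $L$ meets $\overline\omega$, and
\begin{equation}\label{dens}
\exists c>0,\ \forall p\in\overline\omega,\ \forall\delta\in(0,1],\quad\operatorname{vol}\big(\omega\cap B(p,\delta)\big)\ge c\,\delta^d.
\end{equation}
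\item[$(iii)$] $M$ is flat.
\end{itemize}
Then \eqref{syst} is null-controllable from $\omega$ in every time $T>0$, and $C_T\le\exp(C(1+T^{-m}))$. Here $m=3$ in cases $(ii)$ and $(iii)$, and $m>3$ is arbitrary in case $(i)$, with $C$ depending on $m$.
\end{theorem}

Condition \eqref{dens} holds for Lipschitz open sets. If every geodesic meets $\omega$ itself, which is the geometric control condition of \cite{BLR}, no regularity is needed. Indeed, by compactness, $\omega$ then contains a finite union of small balls satisfying $(ii)$. Case $(iii)$ is the analogue of the Euclidean results recalled above, and is included to complete the picture.

In contrast with the heat equation, some geometric assumption is needed.

\begin{theorem}\label{nec}
Assume that some non-zero function $\psi\ge0$ in $C^1(SM)$ is invariant under the geodesic flow and vanishes above $\omega$. Then there is $T_0>0$ such that \eqref{syst} is not null-controllable from $\omega$ in any time $T<T_0$.
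\end{theorem}

\begin{corollary}\label{cor}
Let $\omega$ be a non-empty Lipschitz open set. If the geodesic flow on $SM$ is periodic, then \eqref{syst} is null-controllable from $\omega$ in every positive time if and only if every geodesic meets $\overline\omega$. In particular, when $M$ has constant curvature, small-time null-controllability always holds if the curvature is non-positive, and is equivalent to this condition if the curvature is positive.
\end{corollary}

Thus \eqref{syst} behaves like the Schr\"odinger equation rather than the heat equation. For the former, geometric control is sufficient \cite{Le92} and essentially necessary on spheres \cite{Ma}, while any open set works on tori \cite{Ja} and on negatively curved surfaces \cite{DJ,DJN}. We borrow from \cite{DJ} the idea of exploiting the density of unstable leaves. We use no fractal uncertainty principle, and all the dimensions are treated at once in constant curvature.

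The difficulty lies in the large velocities. At speed $R$, curvature acts on the time scale $1/R$, and continuing a solution to a fixed complex neighborhood of $M$ costs a factor $e^{CR^3}$. The damping only provides $e^{-c\tau R^2}$ in time $\tau$. In case $(ii)$, we close this gap by continuing the solution to a short distance from $\omega$ and then following the flow. In case $(i)$, we continue it along the unstable leaves only. A displacement along such a leaf becomes tiny in the past, where it can be undone cheaply.

Differentiating with respect to a parameter in a change of variables goes back to \cite{AC,An}. Our deformations are local, nonlinear counterparts of the time-dependent vector fields used for kinetic smoothing in \cite{CLX}. The passage from interpolation inequalities to observability follows \cite{Mi,AEWZ}.

We do not treat non-analytic metrics, variable negative curvature in dimension $d\ge3$, or large times on the sphere.

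\subsection{Outline of the work}
Section~\ref{s2} establishes the analytic continuation estimate. Theorem~\ref{main} is proved in Section~\ref{s3}, and Theorem~\ref{nec} and Corollary~\ref{cor} in Section~\ref{s4}. The appendix collects the facts on well-posedness and duality.

\section{Analyticity along a trajectory}\label{s2}

We work in a chart, possibly moving, with variables adapted to a speed $R$. The parameter $\eps$ will be $R^{-3}$. Write $B_r$ for the ball of $\rr^d$ of radius $r$ centered at $0$, $\jw=(1+|w|^2)^{1/2}$ and $D=\partial_s+w\cdot\nabla_x$. Dots denote derivatives in $s$.

Let $K\ge1$, $0<r\le1/(5K)$, $0<\eps\le1$, $S\ge1$ and $I=[-S,0]$. On $I\times B_{4r}\times\rr^d$, consider
\begin{equation}\label{L}
\mathcal L=Z-\eps\dv_w(a\nabla_w)+\ell\cdot\ell,\qquad Z=D+\beta\cdot\nabla_w .
\end{equation}
We make three assumptions.

\smallskip\noindent
\textbf{(A1)} The matrix $a(s,x)\ge K^{-1}$ is real symmetric. The $\rr^d$-valued functions $\beta(s,x,w)$ and $\ell(s,x,w)$ are polynomials in $w$ of degrees at most $2$ and $1$, and $\ell(s,0,0)$ is bounded. All coefficients are measurable in $s$. Those of $a$, $\beta$ and $\eps^{1/6}(\ell-\ell(s,0,0))$ extend holomorphically to $\{x\in\cc^d:|x|<1/K\}$, where they are bounded by $K$.

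\smallskip\noindent
\textbf{(A2)} We are given a continuous function $J:I\to[\sqrt\eps,1]$ and a holomorphic map $z\mapsto j(\cdot,z)$ from the unit ball of $\cc^N$ to $C^2(I,\cc^d)$. The function $j$ is real for real $z$, vanishes for $s$ near $-S$, and
\[
\mathfrak j:=|j|+|\dot j|+|\ddot j|\le|z|J(s).
\]

Fix $\zeta\in C_0^\infty(B_{2r})$ equal to $1$ on $B_r$, and set
\[
y=\zeta(x)j(s,z),\qquad Y=\mathrm{Id}+\partial_xy,\qquad\Psi_z(s,x,w)=(s,x+y,w+Dy),
\]
\[
a_z=Y^{-1}(a\circ\Psi_z)Y^{-T},\qquad\beta_z=Y^{-1}(\beta\circ\Psi_z-D^2y),\qquad\ell_z=\ell\circ\Psi_z .
\]
For complex $|z|\le\rho_0$, with $\rho_0$ depending on $d,K,r$, these functions are well defined and holomorphic in $z$. They satisfy
\begin{equation}\label{pert}
|a_z-a|\le C\mathfrak j,\qquad|\beta_z-\beta|\le C\mathfrak j\jw^2,\qquad|\ell_z-\ell|\le C\eps^{-1/6}\mathfrak j\jw .
\end{equation}

\smallskip\noindent
\textbf{(A3)} There are a $C^1$ function $\Phi(s,x,w)$ and constants $K_1\ge1$, $\lambda\ge0$ such that
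\[
\Phi\ge K_1^{-1}J^2|w|^3,\qquad\Phi+|\partial_s\Phi|+|\nabla_x\Phi|+\jw|\nabla_w\Phi|\le K_1\jw^3,
\]
and, for $0<|z|\le\rho_0$,
\begin{equation}\label{HJ}
|\nabla_w\Phi|^2+J^2|w|^4+|z|^{-2}|\beta_z-\beta|^2\le K_1(Z\Phi+\lambda).
\end{equation}

By a solution of $\mathcal Lg=0$, we mean a distributional solution $g\in C(I,L^2(B_{4r}\times\rr^d))$ with $\nabla_wg\in L^2(I\times B_{4r}\times\rr^d)$. No boundary condition is imposed.

\begin{proposition}\label{key}
Under \emph{(A1)--(A3)}, there are $\rho,C>0$, depending only on $d,K,r,K_1$, with the following property. For every solution of $\mathcal Lg=0$, the map
\[
z\longmapsto e^{-\Phi(0,x,w)/\eps}\,g\big(0,x+j(0,z),w+\dot j(0,z)\big)\in L^2(B_r\times\rr^d),
\]
defined for real $|z|<\rho$, extends holomorphically to the complex ball $|z|<\rho$. Its norm there is at most
\[
\exp\big(CS(\eps^{-1/3}+\lambda/\eps)\big)\sup_{s\in I}\|g(s)\|_{L^2}.
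\]
\end{proposition}

\begin{proof}
\textit{Step 1: Real deformations.} Take $\chi\in C_0^\infty(B_{3r})$ equal to $1$ on $B_{2r}$. Then $\mathcal L(\chi g)=f$, where $f=(w\cdot\nabla\chi)g$ vanishes for $x\in B_{2r}$. For small real $z$, the map $\Psi_z$ is a diffeomorphism, equal to the identity for $x\notin B_{2r}$. Hence $f\circ\Psi_z=f$. For any function $G$,
\[
D(G\circ\Psi_z)=(DG)\circ\Psi_z+D^2y\cdot(\nabla_wG)\circ\Psi_z,\qquad\nabla_w(G\circ\Psi_z)=Y^T(\nabla_wG)\circ\Psi_z .
\]
Since $Y$ does not depend on $w$, the function $h_z=(\chi g)\circ\Psi_z$ solves
\begin{equation}\label{hz}
\mathcal L_zh_z=f,\quad h_z(-S)=\chi g(-S),\qquad\mathcal L_z=D+\beta_z\cdot\nabla_w-\eps\dv_w(a_z\nabla_w)+\ell_z\cdot\ell_z .
\end{equation}
The data and the transport operator $D$ do not depend on $z$. This is what will allow us to solve \eqref{hz} for complex $z$.

\smallskip\noindent
\textit{Step 2: Coercivity for complex $z$.} Take $0\le\chi_1\in C_0^\infty(B_{4r})$ equal to $1$ on $B_{3r}$, and put $W=-\eta\chi_1\Phi/\eps$, with $0<\eta\le1$ to be chosen. For $x\in\rr^d\setminus B_{3r}$, redefine $\mathcal L_z$ as $D-\eps\Delta_w+\Lambda\jw^4$, with $\Lambda$ large. This does not affect \eqref{hz}, as $h_z$ is supported in $\{x\in B_{3r}\}$. Write $e^W\mathcal L_ze^{-W}=D+\mathcal A_z(s)$. Then $\mathcal A_z(s)$ is bounded, uniformly in $s$ and $z$, from
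\[
V=\{k:\ \nabla_wk,\ \jw^2k\in L^2(\rr^{2d})\}
\]
to $V'$, and it depends holomorphically on $z$. Over $B_{3r}$, the integrand of $\langle\mathcal A_zk,k\rangle$ is
\[
\eps a_z(\nabla k-k\nabla W)\cdot(\nabla\bar k+\bar k\nabla W)+\beta_z\cdot(\nabla k-k\nabla W)\bar k+(\ell_z\cdot\ell_z-DW)|k|^2,
\]
where $\nabla=\nabla_w$. We split $\beta_z=\beta+(\beta_z-\beta)$, integrate $\re(\beta\cdot\nabla k\,\bar k)$ by parts in $w$, and use $\re(\ell_z\cdot\ell_z)\ge-|\ell_z-\ell|^2$. For small $|z|$, \eqref{pert} and the Cauchy-Schwarz inequality give
\[
\re\langle\mathcal A_zk,k\rangle\ge c\eps\|\nabla_wk\|^2+\int p\,|k|^2,
\]
where, over $B_{3r}$,
\[
p=\eps^{-1}\big(\eta Z\Phi-C\eta^2|\nabla_w\Phi|^2-C|\beta_z-\beta|^2\big)-C\jw-C\eps^{-1/3}J^2\jw^2 .
\]
Choose $\eta$ small, and then $\rho$ small. By \eqref{HJ}, for $|z|<\rho$, the first term of $p$ is at least
\[
\frac{\eta}{2\eps}(Z\Phi+\lambda)-\frac\lambda\eps\ge c\,\frac{J^2}\eps|w|^4-\frac\lambda\eps .
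\]
Since $1\le J^2/\eps\le1/\eps$, the quartic term absorbs the last two terms of $p$, up to $C\eps^{-1/3}$. Thus
\begin{equation}\label{pot}
p\ge c\jw^4-C(\eps^{-1/3}+\lambda/\eps).
\end{equation}
Outside $B_{3r}$, we have $p=\Lambda\jw^4-DW-\eps|\nabla_wW|^2$. So \eqref{pot} holds there as well when $\Lambda$ is a large multiple of $1/\eps$.

\smallskip\noindent
\textit{Step 3: Continuation.} By Lemma~\ref{lions} in the appendix, the problem
\[
(D+\mathcal A_z)k_z=e^Wf,\qquad k_z(-S)=e^W\chi g(-S),
\]
has a unique solution in $\mathcal Y=\{k\in L^2(I,V):Dk\in L^2(I,V')\}\subset C(I,L^2)$. It is obtained by inverting an isomorphism which depends holomorphically on $z$, so $z\mapsto k_z(0)\in L^2$ is holomorphic. Over $B_{3r}$, we have $W\le-\eta|w|^3/K_1$, whence $|e^Wf|\le C|g|$. The energy identity, \eqref{pot} and Gronwall's lemma give the announced bound for $\|k_z(0)\|$.

For real $z$, the same decay of $e^W$ shows that $e^Wh_z\in\mathcal Y$. By uniqueness, $k_z=e^Wh_z$. It remains to restrict to $B_r$ and to multiply by $e^{-(1-\eta)\Phi(0,\cdot)/\eps}\le1$.
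\end{proof}

Fast particles leave a small ball quickly. This is expressed by the function
\[
\Theta(x,w)=|w|^3+\frac{|w|^2\,x\cdot w}{8r}.
\]
For $x\in B_{4r}$, it satisfies $\frac12|w|^3\le\Theta\le\frac32|w|^3$, $|\nabla_w\Theta|\le5|w|^2$ and $D\Theta=|w|^4/(8r)$. From now on, $r$ is fixed so small, in terms of $K$, that every $\beta$ as in (A1) satisfies
\begin{equation}\label{theta}
(D+\beta\cdot\nabla_w)\Theta\ge|w|^4-C|w|^2\big(|\beta(s,x,0)|+|w|\big).
\end{equation}
We also fix a smooth function $\vartheta$ which vanishes near $(-\infty,0]$ and equals $1$ on $[\frac12,\infty)$.

\begin{corollary}\label{iso}
Assume \emph{(A1)}, with $S=1$, and let $\sqrt\eps\le\delta\le1$. If $\mathcal Lg=0$, then for all $x\in B_{r/2}$ and $\alpha\in\mathbb N^d$,
\[
\|\partial_x^\alpha g(0,x,\cdot)\|_{L^2(B_1)}\le|\alpha|!\,(C/\delta)^{|\alpha|}\exp\big(C(\eps^{-1/3}+\delta^2/\eps)\big)\sup_{s\in I}\|g(s)\|_{L^2},
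\]
where $C$ depends only on $d$ and $K$.
\end{corollary}

\begin{proof}
Take $j=c\,\delta\vartheta(s+1)z$ with $z\in\cc^d$, $J=\delta$ and $\Phi=\delta^2\Theta$. By \eqref{pert} and \eqref{theta}, (A3) holds with $\lambda=C\delta^2$. Proposition~\ref{key} and Cauchy's inequalities bound $\partial_x^\alpha g(0)$ in $L^2(B_r\times B_1)$. The Sobolev embedding in $x$ then costs a power of $1/\delta$, which is at most $\exp(C\eps^{-1/3})$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s3}

The reflection $v\mapsto-v$ conjugates $P(t)^*$ to $P(t)$, and our assumptions are invariant under time reversal. It is therefore enough to prove \eqref{obs} for the solutions of
\begin{equation}\label{hom}
\partial_tg+P(t)g=0.
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(TM)$, $\|\cdot\|_E$ for that of $L^2(E)$, and $\|\cdot\|_\omega$ when $E=\{x\in\omega\}$.

We use two tools. The first is the weighted energy estimate, proved in the appendix. Let $W(t,x,v)$ be real and locally Lipschitz, with $W$, $\nabla_vW$ and $(\partial_t+H)W$ bounded. If
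\[
(\partial_t+H)W+F\cdot\nabla_vW+a\nabla_vW\cdot\nabla_vW-\kappa|v|^2\le\Gamma,
\]
then
\begin{equation}\label{energy}
\|e^Wg(t')\|\le e^{\Gamma(t'-t)}\|e^Wg(t)\|,\qquad t\le t'.
\end{equation}
In particular, $\|g(t)\|$ is non-increasing. The second is a theorem of Vessella \cite{Ve}, in the form given in \cite[Theorem~4]{AEWZ}. It extends to Hilbert-valued functions by taking scalar products.

\begin{lemma}\label{ves}
Let $G$ be a Hilbert-valued function on the ball $B_{2\varrho}\subset\rr^n$, with $\|\partial^\alpha G\|\le\cM|\alpha|!(b\varrho)^{-|\alpha|}$ for all $\alpha$, where $0<b\le1$. Let $E\subset B_\varrho$ be measurable, with $|E|\ge b|B_\varrho|$. Then
\[
\sup_{B_\varrho}\|G\|\le C\Big(\frac1{|E|}\int_E\|G\|\Big)^\theta\cM^{1-\theta},
\]
where $C>0$ and $0<\theta\le1/2$ depend only on $n$ and $b$.
\end{lemma}

Let $\nu=0$ in cases $(ii)$ and $(iii)$, and let $0<\nu<1/3$ in case $(i)$. The core of the proof is the following estimate.

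\begin{proposition}\label{short}
There are $C_0,C>0$ such that, for $0<\tau\le1$, $t_1=t_0+\tau$ and $\mu\ge C_0\tau^{-3}$, all the solutions of \eqref{hom} on $[t_0,t_1]$ satisfy
\[
\|g(t_1)\|\le e^{C\mu^{1+\nu}}\cO+e^{-\mu}\cN,
\]
where $\cO=\|g(t_1)\|_\omega+\big(\int_{t_0}^{t_1}\|g(t)\|_\omega^2dt\big)^{1/2}$ and $\cN=\|g(t_0)\|$.
\end{proposition}

In its proof, the constants are independent of $g,t_0,\tau,\mu$. The constant $C_0$ is chosen last, so $\mu$ is as large as we wish. We say that a set $E\subset TM$ is \emph{observed} if
\[
\|g(t_1)\|_E\le e^{C\mu^{1+\nu}}\cO+e^{-2\mu}\cN,
\]
with a uniform constant $C$. It suffices to cover $TM$ by $\mu^C$ observed sets. We shall repeatedly use Young's inequality
\begin{equation}\label{young}
\Lambda\cO^\theta\cN^{1-\theta}\le(\Lambda e^{3\mu})^{1/\theta}\cO+e^{-3\mu}\cN,\qquad\Lambda>0,\ 0<\theta\le1 .
\end{equation}

\subsection{Very large and small velocities}
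Apply \eqref{energy} with $W=c(t-t_0)\min(|v|,\mu^{3/4})^2$. For small $c$, the term $\kappa|v|^2$ allows us to take $\Gamma=C$. Since $\tau\mu^{3/2}\ge\mu^{7/6}$, the set $\{|v|\ge\mu^{3/4}\}$ is observed.

\begin{lemma}\label{low}
There are $C,\theta,\delta_0>0$ such that, for $R\ge1$ and $t_0+1/R\le t\le t_1$,
\begin{equation}\label{low1}
\|g(t)\|_{\{|v|\le R\}}\le e^{CR^3}\|g(t)\|_\omega^\theta\,\cN^{1-\theta}.
\end{equation}
If moreover \eqref{dens} holds, $p\in\overline\omega$ and $R^{-3/2}\le\delta\le\delta_0$, then
\begin{equation}\label{low2}
\|g(t)\|_{\{x\in B(p,\delta),\,|v|\le R\}}\le e^{C(R+R^3\delta^2)}\|g(t)\|_\omega^\theta\,\cN^{1-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
Use normal coordinates centered at a point of $M$, and let $\mathsf g(x)$ be the matrix of the metric. With $R'=2R$, the function $g(t+s/R',x,R'w)$ solves an equation of the form \eqref{L} on $[-1,0]$. Here $\eps=R'^{-3}$, $\ell=(\kappa R')^{1/2}\mathsf g(x)^{1/2}w$, and $\beta$ is the sum of the Christoffel term and of $R'^{-2}F$. By compactness, (A1) holds with a uniform $K$. We may assume that $\{|w|\le1\}$ lies between $\{|v|\le R\}$ and $\{|v|\le4R\}$.

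Corollary~\ref{iso}, Lemma~\ref{ves} on the ball of radius $\delta$ centered at $p$, and \eqref{dens} give \eqref{low2}. The powers of $1/\delta$ are absorbed by $e^{CR}$.

Next, cover $M$ by finitely many balls $U_k$ of radius $r/4$, each of which meets $\omega$ or one of the preceding ones. Let $E_k\subset U_k$ be this intersection. Corollary~\ref{iso} with $\delta=1$ and Lemma~\ref{ves} give
\[
\|g(t)\|_{\{x\in U_k,\,|v|\le R\}}\le e^{CR^3}\|g(t)\|_{\{x\in E_k,\,|v|\le4R\}}^\theta\,\cN^{1-\theta}.
\]
Induction on $k$ proves \eqref{low1}, with a smaller $\theta$.
\end{proof}

By \eqref{low1} and \eqref{young}, the set $\{|v|\le A\mu^{(1+\nu)/3}\}$ is observed for each fixed $A\ge1$. It remains to deal with the speeds
\begin{equation}\label{range}
A\mu^{(1+\nu)/3}\le R\le\mu^{3/4}.
\end{equation}

\subsection{The flat case}
Lift $g$ to $\rr^d\times\rr^d$, and let $R_0=\mu^{1/3}$. For any $(x_0,v_0)$, the function
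\[
g\big(t_1+s/R_0,\ x_0+sv_0/R_0+x,\ v_0+R_0w\big)
\]
solves an equation of the form \eqref{L}, with $\eps=1/\mu$, $\beta=R_0^{-2}F$ and $\ell=(\kappa/R_0)^{1/2}(v_0+R_0w)$. Assumption (A1) holds uniformly in $(x_0,v_0)$. Apply Corollary~\ref{iso} with $\delta=1$, and then Lemma~\ref{ves} on a ball containing a bounded fundamental domain $\mathcal D$. By \eqref{young}, the image of $\mathcal D\times B(v_0,R_0)$ in $TM$ is observed. Since $\mu^C$ such sets cover $\{|v|\le\mu^{3/4}\}$, Proposition~\ref{short} follows in case $(iii)$.

\medskip
For the other two cases, fix $R$ as in \eqref{range} and $\xi\in SM$. Let $\bB(\xi,\varsigma)$ denote the balls of $TM$ for the Sasaki metric, and set
\[
\tilde g(s,x,w)=R^{d/2}g(t_1+s/R,x,Rw),\qquad\mathcal G(\xi,\varsigma)=\|\tilde g(0)\|_{\bB(\xi,\varsigma)}.
\]
The speeds \eqref{range} are covered by $\mu^C$ dilated balls $\{(x,Rw):(x,w)\in\bB(\xi,R^{-2})\}$. It is thus enough to prove that
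\begin{equation}\label{goal}
\mathcal G(\xi,R^{-2})\le e^{C\mu^{1+\nu}}\cO+e^{-2\mu}\cN .
\end{equation}

\subsection{The case of geometric control}
Assume $(ii)$. For $0<\delta\le1/2$ and $-L-1\le s\le0$, define on $TM$
\[
\Xi(s,\cdot)=\min\Big(\big(\operatorname{dist}(\varphi_{-s}(\cdot),\xi)-\delta/2\big)_+,\ \delta/2\Big).
\]
This function is uniformly Lipschitz and is transported by the geodesic flow. It vanishes on $\varphi_s\bB(\xi,\delta/2)$ and equals $\delta/2$ outside $\varphi_s\bB(\xi,\delta)$. Apply \eqref{energy} with
\[
W=-\eta R^3\delta\,\Xi\big(R(t-t_1),x,v/R\big),\qquad\Gamma=C(1+\eta^2R^4\delta^2),
\]
on a time interval of length at most $(L+1)/R$. Fix $\eta>0$ so small that the resulting growth factor is at most $C\exp(\eta R^3\delta^2/4)$. Then define $\delta$ by $\eta R^3\delta^2=12\mu$. If $A$ is large in \eqref{range}, then $\delta$ is as small as we wish and $(L+2)/R\le\tau$. We obtain
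\begin{equation}\label{transp}
\mathcal G(\xi,\delta/2)\le Ce^{3\mu}\|\tilde g(s)\|_{\varphi_s\bB(\xi,\delta)}+Ce^{-3\mu}\cN,\qquad-L-1\le s\le0 .
\end{equation}

For some $s_0\in[-L,0]$, the base point $p$ of $\varphi_{s_0}\xi$ belongs to $\overline\omega$. If $s_0-\delta\le s\le s_0$, then
\[
\varphi_s\bB(\xi,\delta)\subset\{x\in B(p,C\delta),\ |w|\le2\}.
\]
We choose $s$ in this interval so that $\|g(t_1+s/R)\|_\omega^2\le(R/\delta)\cO^2$. By \eqref{low2}, applied with $2R$ and $C\delta$, the first term on the right of \eqref{transp} is at most $e^{C\mu}\cO^\theta\cN^{1-\theta}$. As $\delta/2\ge R^{-2}$, \eqref{young} gives \eqref{goal}.

\subsection{The case of negative curvature}
Assume $(i)$, and take $A=1$. In both situations, the sectional curvature is negative and depends only on the point.

\smallskip\noindent
\textit{Step 1: A moving chart.} Let $\gamma$ be the geodesic with $\dot\gamma(0)=\xi$, and let $(e_i)$ be a parallel orthonormal frame along it, with $e_d=\dot\gamma$. We use the chart
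\[
x=(x',x_d)\longmapsto\exp_{\gamma(s)}\Big(\sum_ix_ie_i(s)\Big),
\]
and we label a tangent vector by the value $w=\dot x$ of a curve having that velocity at time $s$. The geodesic equation reads $\ddot x=\beta^0(s,x,\dot x)$, where $\beta^0$ is a polynomial of degree two in $w$. The function $\tilde g$ solves an equation of the form \eqref{L}, with
\[
\eps=R^{-3},\qquad\beta=\beta^0+R^{-2}\beta^1(s,x).
\]
The frame bundle is compact and the exponential map is analytic. Hence (A1) holds, for $\beta^0$ and $\beta^1$ as well as for $\beta$, with $K$ independent of $\xi$ and $R$.

The curve $x=0$ is a geodesic, and the linearized equation along it is the Jacobi equation. Therefore
\begin{equation}\label{jac}
\beta^0(s,x,w)=(\mathsf k(s)x',0)+O(|x|^2+|w|^2),
\end{equation}
where $-\mathsf k(s)$ is the curvature at $\gamma(s)$. Fix $0<k_0\le k_1$ with $k_0^2\le\mathsf k\le k_1^2$. The Riccati equation $\dot U+U^2=\mathsf k$ has two global solutions $U_\pm$, with $k_0\le\pm U_\pm\le k_1$. Set
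\[
J(s)=\exp\int_0^sU_+,\qquad\text{so that }\ddot J=\mathsf kJ,
\]
and define $S$ by $J(-S)^2=\eps$. Then $S$ is comparable to $\log R$. For large $\mu$, we have $S\ge1$ and $S/R\le\mu^{-1/3}\le\tau$. This is where $\nu>0$ is first used.

\smallskip\noindent
\textit{Step 2: The complexified unstable leaf.} If $|f|\le J^2$ on $(-\infty,0]$, the equation $\ddot y=(\mathsf ky',0)+f$ has the solution
\[
y'(s)=J(s)\int_0^s\frac{ds_1}{J(s_1)^2}\int_{-\infty}^{s_1}J(s_2)f'(s_2)\,ds_2,\qquad y_d(s)=\int_{-\infty}^s\int_{-\infty}^{s_1}f_d(s_2)\,ds_2\,ds_1,
\]
which satisfies $|y|+|\dot y|\le CJ$. We apply the contraction principle to \eqref{jac}, with the norm $\sup_{s\le0}(|y|+|\dot y|)/J$. For small $z\in\cc^{d-1}$, it yields a solution $\mathbf j(s,z)$ of $\ddot{\mathbf j}=\beta^0(s,\mathbf j,\dot{\mathbf j})$ on $(-\infty,0]$. This solution is holomorphic in $z$, real for real $z$, and
\[
\mathbf j=(Jz,0)+O(|z|^2J),\qquad\dot{\mathbf j}=(\dot Jz,0)+O(|z|^2J),\qquad\ddot{\mathbf j}=O(|z|J).
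\]
For real $z$, it represents a geodesic which converges to $\gamma$ in the past. Its velocity $\xi_z$ at $s=0$ thus lies on the strong unstable leaf of $\xi$. This leaf has dimension $d-1$. By the above expansions, $z\mapsto\xi_z$ is a bi-Lipschitz parametrization of a neighborhood of $\xi$ in it, with uniform constants. We set
\[
\sigma=(\log R)^{-1/2},\qquad j(s,z)=\vartheta(s+S)\,\mathbf j(s,\sigma z).
\]
Then $\mathfrak j\le C\sigma|z|J$, and (A2) holds for large $R$.

\smallskip\noindent
\textit{Step 3: The weight.} Write $Z^0=D+\beta^0\cdot\nabla_w$, and consider
\[
Q=|w'-U_+x'|^2+|w'-U_-x'|^2+k_0^2x_d^2+w_d^2,
\]
which is comparable to $|x|^2+|w|^2$. By \eqref{jac} and the Riccati equation,
\[
Z^0(w'-U_\pm x')=-U_\pm(w'-U_\pm x')+O(Q).
\]
Moreover, $2k_0^2|x_dw_d|\le k_0(k_0^2x_d^2+w_d^2)$. Hence
\begin{equation}\label{Q}
Z^0Q\ge-2U_+Q-CQ^{3/2}.
\end{equation}
It is essential here that the largest contraction rate equals the expansion rate $U_+$ of $J$.

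Let $q=\min(1,\sqrt Q/\delta_1)$ and $\phi=3q^2-2q^3$. The constant $\delta_1>0$ is small, and in particular $q<1$ implies $|x|<r$. The function $\phi$ is $C^1$, with $\phi\ge q^2$ and $|\nabla_w\phi|\le Cq$. Since $d\phi/d(q^2)=3(1-q)$, \eqref{Q} gives, for small $\delta_1$,
\[
(Z^0+2U_+)\phi\ge3(1-q)(-2U_+q^2-C\delta_1q^3)+2U_+(3q^2-2q^3)\ge k_0q^3 .
\]
On the other hand, $|\beta^0(s,x,0)|\le C|x|$. So \eqref{theta} yields
\[
Z^0\Theta\ge|w|^4-C|w|^2(|x|+|w|)\ge\tfrac12|w|^4-Cq^3,
\]
as one sees by distinguishing the cases $q<1$ and $q=1$. For a large constant $A'\ge1$, the function $\Xi=A'\phi+\Theta$ therefore satisfies
\[
(Z^0+2U_+)\Xi\ge\tfrac12|w|^4,\qquad\Xi\ge q^2,\qquad|\nabla_w\Xi|\le C(q+|w|^2).
\]
We define
\[
\Phi=\Big(2+\frac sS\Big)(J^2+J^4)\,\Xi .
\]
Since $\dot J=U_+J$,
\begin{align}
Z^0\Phi&=\frac{J^2+J^4}S\,\Xi+\Big(2+\frac sS\Big)\Big((J^2+J^4)(Z^0+2U_+)\Xi+2U_+J^4\Xi\Big)\notag\\
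&\ge c\Big(\frac{J^2q^2}S+J^2|w|^4+J^4q^2\Big).\label{ZPhi}
\end{align}
In particular, $|\nabla_w\Phi|^2\le CZ^0\Phi$, and consequently
\begin{equation}\label{ZZ}
Z\Phi\ge Z^0\Phi-CR^{-2}|\nabla_w\Phi|\ge\tfrac12Z^0\Phi-C\eps .
\end{equation}

We claim that
\begin{equation}\label{defect}
|\beta_z-\beta|\le C\sigma|z|\big(Jq+J|w|^2+\sqrt\eps\big).
\end{equation}
Where $q=1$, this follows from \eqref{pert}. So it does where $s\le1-S$, because $J\le C\sqrt\eps$ there. Elsewhere, both cut-offs equal $1$ and $j$ solves the geodesic equation, so that
\[
\beta_z-\beta=\beta^0(s,x+j,w+\dot j)-\beta^0(s,j,\dot j)-\beta^0(s,x,w)+O(R^{-2}\sigma|z|).
\]
The sum of the first three terms vanishes when $(x,w)=0$ and when $(j,\dot j)=0$. It is thus $O(\sigma|z|Jq)$, which proves \eqref{defect}.

As $\sigma^2\le C/S$, the estimates \eqref{ZPhi}, \eqref{ZZ} and \eqref{defect} give \eqref{HJ} with $\lambda=C\eps$. The other conditions in (A3) are clear, and all the constants are uniform. Proposition~\ref{key} thus applies, and its exponential factor is at most $e^{CR\log R}$.

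\smallskip\noindent
\textit{Step 4: Propagation along the leaves.} Let $\mathcal U(\xi,\varrho)$ denote the closed ball of radius $\varrho$ centered at $\xi$ in the strong unstable leaf of $\xi$, for the induced length metric. Let $\varsigma\le1/R$, and let $G(z)$ be the restriction of
\[
\tilde g\big(0,x+j(0,z),w+\dot j(0,z)\big)
\]
to $\{|(x,w)|<\varsigma/C\}$. On this set, $\Phi(0,\cdot)/\eps\le CR$. Hence $G$ is holomorphic for $|z|<\rho$, with $\|G(z)\|\le e^{CR\log R}\cN$. The chart is uniformly bi-Lipschitz near the origin. So, if $C$ is large, we have for real $z$
\[
C^{-1}\mathcal G(\xi_{\sigma z},\varsigma/C^2)\le\|G(z)\|\le C\,\mathcal G(\xi_{\sigma z},\varsigma).
\]
Choose $\varrho=c\sigma$ so that $\mathcal U(\xi,2\varrho)\subset\{\xi_{\sigma z}:|z|<\rho/4\}$. The real $z$ such that $\xi_{\sigma z}\in\mathcal U(\xi,\varrho)$ contain a ball of fixed radius. Put $\cM=e^\mu\cN$, and recall that $R\le\mu^{3/4}$. Cauchy's inequalities and Lemma~\ref{ves} give fixed constants $C_1>1$ and $\theta>0$ such that, for every $\xi\in SM$,
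\begin{equation}\label{three}
\sup_{\mathcal U(\xi,2\varrho)}\mathcal G(\cdot,\varsigma/C_1)\le\Big(\sup_{\mathcal U(\xi,\varrho)}\mathcal G(\cdot,\varsigma)\Big)^\theta\cM^{1-\theta}.
\end{equation}

Let $\mathcal S_0$ be the set of unit vectors above a fixed open ball $\omega'\Subset\omega$. Set
\[
\mathcal S_n=\bigcup_{\xi\in\mathcal S_0}\mathcal U(\xi,n\varrho),\qquad m_n=\sup_{\mathcal S_n}\mathcal G(\cdot,C_1^{-n}/R).
\]
For large $R$, we have $m_1\le\|g(t_1)\|_\omega\le\cO$. Every point of $\mathcal S_{n+1}$ lies in $\mathcal U(\xi,2\varrho)$ for some $\xi\in\mathcal S_{n-1}$, and then $\mathcal U(\xi,\varrho)\subset\mathcal S_n$. So \eqref{three} gives $m_{n+1}\le m_n^\theta\cM^{1-\theta}$.

On a closed negatively curved manifold, every strong unstable leaf is dense in $SM$ \cite{Ano,Eb}. The leaves vary continuously. By compactness, there is thus $L>0$ such that every $\mathcal U(\xi,L)$ meets $\mathcal S_0$. It follows that $\mathcal S_n=SM$ for some $n\le C\sqrt{\log R}$. For large $\mu$, this integer satisfies $C_1^{-n}\ge1/R$ and $\theta_*:=\theta^{n-1}\ge\mu^{-\nu}$. Therefore
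\[
\mathcal G(\xi,R^{-2})\le m_n\le e^\mu\cO^{\theta_*}\cN^{1-\theta_*}
\]
for all $\xi\in SM$, and \eqref{young} gives \eqref{goal}. This ends the proof of Proposition~\ref{short}.

\subsection{Conclusion}
Let $\mathcal I^2=\int_0^T\|g(t)\|_\omega^2dt$ and $[t_0,t_0+\tau]\subset[0,T]$, with $\tau\le1$. Apply Proposition~\ref{short} on $[t_0,t']$, where $t'\in[t_0+\tau/2,t_0+\tau]$ is such that $\|g(t')\|_\omega^2\le2\mathcal I^2/\tau$. Since $\|g(t)\|$ is non-increasing, there is $C_2\ge1$ such that
\begin{equation}\label{step}
\|g(t_0+\tau)\|\le e^{C_2\mu^{1+\nu}}\mathcal I+e^{-\mu}\|g(t_0)\|,\qquad\mu\ge C_2\tau^{-3}.
\end{equation}
Starting from $\mu_0\ge C_2$, define
\[
\mu_{k+1}=\mu_k+\frac{\mu_k^{1-\nu}}{4C_2},\qquad\tau_k=(C_2/\mu_k)^{1/3}.
\]
As $\mu_{k+1}\le2\mu_k$, we have
\[
\sum_k\tau_k\le C\int_{\mu_0}^\infty\mu^{\nu-4/3}d\mu,\qquad2C_2(\mu_{k+1}^{1+\nu}-\mu_k^{1+\nu})\le\mu_k .
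\]
The choice $\mu_0=C(1+T^{-3/(1-3\nu)})$ ensures that $\sum\tau_k\le T$. We iterate \eqref{step} backwards from $T$, on consecutive intervals of lengths $\tau_k$. The remainder tends to zero, and we get
\[
\|g(T)\|\le\mathcal I\sum_{k\ge0}\exp\Big(C_2\mu_k^{1+\nu}-\sum_{i<k}\mu_i\Big)\le\mathcal I\,e^{2C_2\mu_0^{1+\nu}}\sum_{k\ge0}e^{-k/4}.
\]
This is \eqref{obs}, with $m=3(1+\nu)/(1-3\nu)$. Theorem~\ref{main} is proved. \qed

\section{Proofs of Theorem~\ref{nec} and Corollary~\ref{cor}}\label{s4}

\begin{proof}[Proof of Theorem~\ref{nec}]
Again, it suffices to consider \eqref{hom}. Normalize $\max\psi=1$, and let $R$ be large. Let $g$ be the solution whose initial datum $g_0$ is the characteristic function of
\[
\{R\le|v|\le3R/2,\ \psi(x,v/|v|)\ge1/2\}.
\]
Then $g\ge0$, and $\|g_0\|^2=\int g_0=cR^d$.

\smallskip\noindent
\textit{Step 1: The observation is small.} Take $0\le b\in C_0^\infty((\frac12,2))$ equal to $1$ on $[1,\frac32]$. The function $\Xi=R\,b(|v|/R)\psi(x,v/|v|)$ satisfies $H\Xi=0$ and $|\nabla_v\Xi|\le C$. It vanishes above $\omega$, and $\Xi\ge R/2$ on the support of $g_0$. Apply \eqref{energy} with $W=-\alpha\Xi$ and $\alpha=c_1R/T\ge1$. If $c_1$ is small, independently of $T$ and $R$, we obtain
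\[
\|g(t)\|_\omega\le e^{C\alpha^2T-\alpha R/2}\|g_0\|\le e^{-c_1R^2/(4T)}\|g_0\|,\qquad0\le t\le T.
\]

\smallskip\noindent
\textit{Step 2: The solution is not too small.} Let $h=(1-|v|^2/(4R^2))_+$. Then $Hh=0$, and
\[
F\cdot\nabla_vh^3+\dv_v(a\nabla_vh^3)\ge c\,\frac{|v|^2}{R^4}h-\frac CRh^2\ge-C'h^3 .
\]
The last inequality follows from Young's inequality if $|v|\ge R$, and from $h\ge3/4$ otherwise. Since $g\ge0$,
\[
\frac d{dt}\int gh^3\ge-(C'+4\kappa R^2)\int gh^3 .
\]
We have $\int g_0h^3\ge cR^d$ and $\|h^3\|\le CR^{d/2}$. Hence
\[
\|g(T)\|\ge c\,e^{-(C'+4\kappa R^2)T}\|g_0\|.
\]
Letting $R\to\infty$ contradicts \eqref{obs} whenever $16\kappa T^2<c_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $L$ be a period of the flow. If every geodesic meets $\overline\omega$, Theorem~\ref{main}$(ii)$ applies. Otherwise, the orbits of all the points of some open subset of $SM$ stay away from $\{x\in\overline\omega\}$. Take a non-zero smooth function $\psi_0\ge0$ supported in this subset. Then $\psi=\int_0^L\psi_0\circ\varphi_s\,ds$ satisfies the assumptions of Theorem~\ref{nec}. Finally, the geodesic flow is periodic in constant positive curvature, and the other signs are covered by Theorem~\ref{main}$(i)$ and $(iii)$.
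\end{proof}

\section{Appendix}

\subsection{Well-posedness}
The following lemma is classical; compare \cite{De}. The spaces $V$ and $\mathcal Y$ are those of the proof of Proposition~\ref{key}.

\begin{lemma}\label{lions}
The space $\mathcal Y$ embeds in $C(I,L^2)$, and $\frac d{ds}\|k\|^2=2\re\langle Dk,k\rangle$ for $k\in\mathcal Y$. Let $\mathcal A(s):V\to V'$ be weakly measurable and uniformly bounded, with
\[
\re\langle\mathcal A(s)k,k\rangle\ge c\|k\|_V^2-C\|k\|^2.
\]
Then $k\mapsto((D+\mathcal A)k,k(-S))$ is an isomorphism from $\mathcal Y$ onto $L^2(I,V')\times L^2$.
\end{lemma}

\begin{proof}
Let $T_n$ be the product of a smooth cut-off in $w$ and of an even mollifier in $x$. These operators commute with $D$ and tend strongly to the identity on $V$ and $V'$. We have $\partial_sT_nk\in L^2(I,V')$, and $w\cdot\nabla_x$ is skew-symmetric. So the energy identity for $T_nk$ is the usual one. Applied to $T_nk-T_{n'}k$, it shows that $T_nk$ converges in $C(I,L^2)$, and it passes to the limit. It implies uniqueness and the a priori estimate.

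For existence, replace $w\cdot\nabla_x$ by the bounded skew-adjoint operator $T_n(w\cdot\nabla_x)T_n$, apply Lions' theorem for parabolic equations, and take a weak limit.
\end{proof}

A solution of \eqref{syst} is a distributional solution $f\in C([0,T],L^2(TM))$ such that $\nabla_vf$ and $|v|f$ belong to $L^2((0,T)\times TM)$. In a chart, and for bounded velocities, $H$ differs from $v\cdot\nabla_x$ by a derivative in $v$ with bounded coefficients. Moreover, $H$ preserves the Liouville measure and commutes with cut-offs in $|v|$. Using a partition of unity, the energy identity of Lemma~\ref{lions} thus extends to $\partial_t+H$ on $TM$. This gives uniqueness. Applied to $e^Wg$, it gives \eqref{energy}.

For existence, add a viscosity $-\eta\Delta_{TM}$, impose Dirichlet conditions on $\{|v|=1/\eta\}$, and let $\eta\to0$ using the energy estimate. By the parabolic maximum principle, this construction also shows that \eqref{hom} preserves non-negativity.

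\subsection{Hilbert uniqueness method}
Let $f$ solve \eqref{syst}, and let $g$ solve the adjoint equation. Polarizing the energy identity gives
\[
(f(T),g(0))=(f_0,g(T))+\int_0^T\big(\mathbf 1_\omega u(t),g(T-t)\big)\,dt .
\]
This identifies the adjoints of the two maps sending $f_0$ and $u$ to $f(T)$. Null-controllability means that the range of the first map is contained in that of the second. By \cite[Lemma~2.48]{Co}, this is equivalent to \eqref{obs}, and the control can then be chosen with $\|u\|_{L^2}\le C_T\|f_0\|_{L^2}$.

\end{document}
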